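\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,left=24mm,right=24mm,top=26mm,bottom=26mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Ric}{Ric}

\title[Boundary sheeting for stable hypersurfaces]
{Boundary sheeting and rigidity for stable minimal hypersurfaces with arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

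\begin{document}

\begin{abstract}
We prove boundary regularity, in every dimension and for every
multiplicity, for stable integral varifolds of codimension one in a
mean-convex domain. If such a varifold is stationary and has no classical
singularities away from a smooth hypersurface $\Gamma$ of the boundary of
the domain, then near $\Gamma$ it is a finite sum of smooth minimal
hypersurfaces with boundary $\Gamma$. No boundary condition is imposed.
The main step is a Bernstein theorem in a wedge of any opening less than
$\pi$. We deduce uniform curvature estimates at the boundary, and the
boundary regularity of limit interfaces of Allen--Cahn solutions with
Dirichlet data and bounded Morse index, in strictly mean-convex domains.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{intro}

The subject of this paper is the behavior of a stable minimal hypersurface
along a fixed boundary which it may reach several times. We want to
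separate the individual sheets from one another and to show that each of
them is smooth up to the boundary. We then apply this result to phase
transitions with Dirichlet boundary conditions.

Let $(N^{n+1},\mathbf g)$ be a smooth Riemannian manifold, $n\ge2$, and let
$\Gamma\subset N$ be a smooth properly embedded submanifold of dimension
$n-1$. We consider integral $n$-varifolds $V$ in $N$. Their weight $\|V\|$
is a Radon measure on $N$ with $\|V\|(\Gamma)=0$, and we write $\spt V$ for
its support. We denote by $\reg V$ the set of points of
$\spt V\setminus\Gamma$ near which the support is a smooth embedded
hypersurface, and by $\sing V$ the rest of $\spt V\setminus\Gamma$.
The unit normal, the second fundamental form, and the gradient of $\reg V$
are $\nu$, $A$, and $\nabla$. Our hypotheses are those of the interior
regularity theory of Wickramasekera \cite{Wic14}, imposed only away from
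$\Gamma$.
\begin{enumerate}[label=(S\arabic*)]
\item $V$ is stationary in $N\setminus\Gamma$.
\item For every $\varphi\in C_c^1(\reg V)$,
\begin{equation*}
 \int_{\reg V}\bigl(|A|^2+\Ric(\nu,\nu)\bigr)\varphi^2\,d\mathcal H^n
 \le\int_{\reg V}|\nabla\varphi|^2\,d\mathcal H^n .
\end{equation*}
\item $V$ has no classical singularity in $N\setminus\Gamma$. That is, there
is no point of $\sing V$ near which the support is a finite union of
$C^{1,\beta}$ hypersurfaces with boundary, meeting only along their common
$C^{1,\beta}$ boundary.
\end{enumerate}
We write $|M|$ for the multiplicity-one varifold of a hypersurface $M$.
A point $p\in\Gamma$ is a \emph{regular boundary point} of $V$ if, in some
neighborhood $O$ of $p$,
\begin{equation}\label{regular}
 V=\sum_{i=1}^k\theta_i|M_i|,\qquad k\ge0,\quad\theta_i\in\{1,2,\dots\},
\end{equation}
where the $M_i$ are smooth properly embedded minimal hypersurfaces in $O$
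with boundary $\Gamma\cap O$, disjoint away from $\Gamma$, whose inner
conormals are pairwise distinct at every point of $\Gamma\cap O$. The model
is an \emph{open book}, by which we mean a finite sum of half-hyperplanes
of $\R^{n+1}$ with a common boundary and positive integer multiplicities.
The empty sum is allowed.

The interior theory for this class is complete. Schoen--Simon \cite{SS81}
proved a sheeting theorem and a compactness theorem for stable
hypersurfaces with a small singular set. Wickramasekera \cite{Wic14} showed
that (S1)--(S3) already force $\sing V$ to have dimension at most $n-7$.
Both results allow arbitrary multiplicity. This is essential for varifolds
obtained by a limiting procedure, such as the Allen--Cahn limits studied by
Tonegawa--Wickramasekera \cite{TW12}.

At the boundary, the basic result is due to Allard \cite{All75}. A
stationary integral varifold is smooth near a boundary point of density
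$1/2$. For area-minimizing currents with a multiplicity-one boundary on a
uniformly convex barrier, Allard also showed that every boundary point has
this density. Hardt--Simon \cite{HS79} removed the convexity for minimizing
hypersurfaces. For stable hypersurfaces, De Lellis--Ramic \cite{DR18} proved
compactness up to the boundary in uniformly convex domains, when the
boundary is attained with multiplicity one.

The regularity theory for boundaries of higher multiplicity has been
developed for area minimizers. White \cite{Whi83} settled the case of
hypersurfaces by decomposing a minimizing current into currents with
multiplicity-one boundaries. De Lellis--Nardulli--Steinbr\"uchel \cite{DNS24}
obtained the structure \eqref{regular} for two-dimensional minimizing
currents of any codimension with boundary on a uniformly convex barrier.
Minimizers of higher dimension were studied by Fleschler \cite{Fle24} and
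Fleschler--Resende \cite{FR24}. In all these results the boundary
multiplicity is prescribed, and this gives a lower bound for the density at
every point of $\Gamma$. A similar absence of lower-density points on the
axis underlies the interior analysis of Minter--Wickramasekera \cite{MW24}
near unions of half-hyperplanes.

For a stable varifold, neither a decomposition nor such a lower bound is
available in advance. The sheets could be joined by small handles
accumulating at $\Gamma$. Two sheets could also merge and leave $\Gamma$
along part of it, so that the density drops there. Our first theorem
excludes both possibilities. We call a smooth domain mean-convex if the
mean curvature of its boundary with respect to the inner normal is
nonnegative, and strictly mean-convex if it is positive.

\begin{theorem}\label{main}
Let $n\ge2$, let $\Omega\subset N$ be a smooth mean-convex domain, and
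suppose that $\Gamma\subset\partial\Omega$. Let $V$ be an integral
$n$-varifold satisfying {\rm(S1)--(S3)}, with
$\spt V\subset\overline\Omega$. Then every point of $\Gamma$ is a regular
boundary point of $V$.
\end{theorem}

In particular, $\sing V$ does not accumulate at $\Gamma$, even when $n\ge7$.
The total multiplicity $\sum_i\theta_i$ is locally constant on $\Gamma$, so
a boundary multiplicity exists although none was prescribed. Some condition
on the position of $V$ is necessary. A minimal graph lying above a thin
obstacle satisfies (S1)--(S3), with $\Gamma$ the edge of the obstacle. Such a
graph can leave $\Gamma$, and it is in general only $C^{1,1/2}$ where it
does so \cite{FS20}.

The proof rests on a classification of entire varifolds. We use coordinates
$X=(x,y,z)\in\R^{n-1}\times\R\times\R$ and set
\begin{equation*}
 \Gamma_0=\{y=z=0\},\qquad W_\Lambda=\{|z|\le\Lambda y\}
 \quad\text{for }0<\Lambda<\infty .
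\end{equation*}
The opening of the wedge $W_\Lambda$ can be any angle less than $\pi$.

\begin{theorem}\label{bernstein}
Let $n\ge2$, and let $V$ be an integral $n$-varifold in $\R^{n+1}$
satisfying {\rm(S1)--(S3)} with $\Gamma=\Gamma_0$. Assume that
\begin{equation*}
 \spt V\subset W_\Lambda,\qquad\sup_{R\ge1}R^{-n}\|V\|(B_R)<\infty .
\end{equation*}
Then $V$ is an open book with boundary $\Gamma_0$.
\end{theorem}

There is no restriction on the dimension. The wedge cannot be omitted,
because half of Enneper's surface is bounded by a line and minimizes area
\cite{Whi96}. P\'erez \cite{Per07} proved that this surface and the
half-plane are the only properly embedded oriented stable minimal surfaces
in $\R^3$ which are bounded by one line and have quadratic area growth.

In a strictly mean-convex domain, the regularity is uniform.

\begin{theorem}\label{compact}
Let $\Omega\subset N$ be a smooth strictly mean-convex domain with compact
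closure, and let $\Gamma\subset\partial\Omega$. For $E<\infty$, let
$\mathcal S_E$ be the set of varifolds in Theorem~\ref{main} with
$\|V\|(N)\le E$. Then $\mathcal S_E$ is compact. If $V_j\to V$ in
$\mathcal S_E$, then near each point of $\Gamma$ the sheets of $V_j$,
repeated according to multiplicity, converge smoothly up to $\Gamma$ to
those of $V$. Consequently, there are $\rho_0,C>0$ such that every
$V\in\mathcal S_E$ has no singular point, and satisfies $|A|\le C$, within
distance $\rho_0$ of $\Gamma$.
\end{theorem}

Since Theorem~\ref{main} needs no information on the multiplicity, it
applies to limits in which that information is lost. Our last result is of
this kind. Let $F(u)=(1-u^2)^2/4$ and $\sigma=\int_{-1}^1\sqrt{2F(s)}\,ds$.
We consider $\varepsilon_j\downarrow0$ and solutions
$u_j\in C^2(\Omega)\cap C(\overline\Omega)$ of
\begin{equation}\label{ac}
 \varepsilon_j^2\Delta u_j=F'(u_j),\qquad|u_j|\le1,\qquad
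 \sup_j\int_\Omega\left(\frac{\varepsilon_j}2|Du_j|^2
       +\frac{F(u_j)}{\varepsilon_j}\right)dX<\infty .
\end{equation}
By Hutchinson--Tonegawa \cite{HT00}, a subsequence of the energy measures
converges locally in $\Omega$ to $\sigma\|V\|$, where $V$ is a stationary
integral varifold in $\Omega$. We extend $V$ by zero and call it a limit
interface. The Morse index of $u_j$ refers to variations with compact
support in $\Omega$.

\begin{theorem}\label{phase}
Let $n\ge2$, let $\Omega\subset\R^{n+1}$ be a bounded smooth strictly
mean-convex domain, and let $\Gamma\subset\partial\Omega$ be a smooth closed
submanifold of dimension $n-1$. Suppose that the solutions in \eqref{ac}
have uniformly bounded Morse index and that, on each compact subset of
$\partial\Omega\setminus\Gamma$, we have $|u_j|=1$ for all large $j$. Then
every limit interface $V$ satisfies
$\spt V\cap\partial\Omega\subset\Gamma$, and every point of $\Gamma$ is a
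regular boundary point of $V$.
\end{theorem}

This is the boundary counterpart of the interior results in
\cite{Gua18,TW12}. Apart from the energy bound, the boundary values are
arbitrary in a shrinking neighborhood of $\Gamma$. They may change sign
there many times.

We now describe the proof of the first two theorems. The mean convexity
confines $V$ to a wedge, and every stationary cone in a wedge is an open
book. The boundary density is therefore a half-integer, and we argue by
induction on it, as in \cite{Wic14}. If an entire varifold is not a cone,
then all its boundary points have density below the density at infinity.
They are regular by the induction hypothesis. The varifold then has fewer
sheets along $\Gamma_0$ than at infinity, so above every point of
$\Gamma_0$ there is a scale at which the number of sheets changes.

We rule this out by testing stability with the length of the projection of
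$\nu$ onto $\Gamma_0$. This function vanishes on the boundary, whatever the
directions of the sheets. With a hyperplane in place of $\Gamma_0$, it is
the test function in Schoen's inequality \cite[Lemma~1]{SS81}. For the
Allen--Cahn equation, the corresponding inequality is Tonegawa's horizontal
form \cite{Ton05} of the Sternberg--Zumbrun inequality \cite{SZ98}.
In our situation it controls only part of the second fundamental form. We
use it in the manner of Florit-Simon--Serra \cite{FSS25} and
Liu--Luo--Wang--Wei--Wei--Wu \cite[Lemma~2.2 and Section~4.1]{LLW26}, who
count the exceptional points of stable phase transitions. If the controlled
quantity vanishes, unique continuation reduces the problem to a
lower-dimensional one. By compactness, a change in the number of sheets at
scale $r$ then costs a fixed multiple of $r^{n-2}$. The total cost in $B_R$
is $O(R^{n-2})$, which is too little to cover the $(n-1)$-dimensional set
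$\Gamma_0\cap B_R$. When $n=2$ the controlled quantity is identically zero,
and we replace it by a weighted total curvature.

Section~\ref{blowup} recalls the known results that we use and describes
the blow-up limits. Section~\ref{direction} contains the two estimates
derived from stability. The induction is carried out in
Section~\ref{induction}, which proves
Theorems~\ref{main}--\ref{compact}. Section~\ref{dirichlet} proves
Theorem~\ref{phase}.

\section{Blow-up limits at the boundary}\label{blowup}

The purpose of this section is to reduce the local problem to entire
varifolds in a wedge. We first state the interior and boundary results on
which the argument depends. We then derive the wedge condition from mean
convexity, determine the cones, and introduce a continuous function which
counts the sheets.

\subsection{Interior compactness and boundary monotonicity}

The interior theory enters through the following statement, which combines
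\cite[Theorems~1 and~2]{SS81} with
\cite[Theorems~3.1 and~3.3 and Section~18]{Wic14}.

\begin{lemma}\label{interior}
Suppose that $V$ satisfies {\rm(S1)--(S3)}. Then $\sing V$ is empty if
$n\le6$, and has Hausdorff dimension at most $n-7$ if $n\ge7$.

Suppose that the metrics $\mathbf g_j$ converge smoothly to $\mathbf g$,
that $V_j$ satisfies {\rm(S1)--(S3)} for $\mathbf g_j$, and that the masses
are locally uniformly bounded. Then a subsequence converges in
$N\setminus\Gamma$ to an integral varifold $V$ satisfying {\rm(S1)--(S3)}
for $\mathbf g$. The supports converge locally in Hausdorff distance in
$N\setminus\Gamma$. Near each point of $\reg V$, the varifold $V_j$ is, for
large $j$, a sum of smooth graphs converging smoothly to $\reg V$.
\end{lemma}

The multiplicity of $V$ is constant on each component of $\reg V$. We have
$\mathcal H^{n-2}(\sing V)=0$, and the interior area ratios are locally
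bounded. Hence, on any compact subset of $N\setminus\Gamma$, there are
Lipschitz functions $0\le\chi_k\le1$, vanishing near $\sing V$, with
\begin{equation}\label{capacity}
 \chi_k\longrightarrow1\quad\|V\|\text{-almost everywhere},\qquad
 \int|\nabla\chi_k|^2\,d\|V\|\longrightarrow0 .
\end{equation}
Multiplying vector fields and test functions by $\chi_k$, we see that the
varifold formed by any collection of components of $\reg V$, with their
multiplicities or with multiplicity one, satisfies (S1) and (S2). It also
satisfies (S3), since its singular set is contained in $\sing V$.

For the boundary results, we embed a neighborhood of a given point of
$\Gamma$ isometrically in a Euclidean space, and let $B_r(a)$ denote the
balls of that space. A varifold satisfying (S1) then has bounded generalized
mean curvature away from $\Gamma$. We write $\omega_n$ for the volume of the
unit ball in $\R^n$. The next lemma is due to Allard
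\cite[Sections~3 and~4]{All75}; see also \cite{Bou16}.

\begin{lemma}\label{allard}
Let $p\in\Gamma$. There are $C,r_0,\delta_0>0$, depending only on the
geometry of $N$ and $\Gamma$ near $p$, such that the following holds for
every integral varifold $V$ satisfying {\rm(S1)}.
\begin{enumerate}[label={\rm(\roman*)}]
\item For $a\in\Gamma\cap B_{r_0}(p)$, the function
$e^{Cr}r^{-n}\|V\|(B_r(a))$ is nondecreasing on $(0,r_0)$. For
$(N,\Gamma)=(\R^{n+1},\Gamma_0)$ we may take $C=0$ and $r_0=\infty$. If the
function is constant in this case, then $X-a$ is tangent to $V$ at
$\|V\|$-almost every $X$.
\item If $p\in\spt V$ and
$\|V\|(B_r(p))\le(\frac12+\delta_0)\omega_nr^n$ for some $r<r_0$, then
$\spt V\cap B_{\delta_0r}(p)$ is a $C^{1,1/2}$ hypersurface with boundary
$\Gamma$, with estimates depending only on $r$ and the geometry. Here $V$
need only be defined in $B_r(p)$.
\end{enumerate}
\end{lemma}

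Boundary Schauder estimates for the minimal surface equation improve (ii)
to bounds on derivatives of every order. By (i), the density
\begin{equation*}
 \Theta(V,a)=\lim_{r\downarrow0}\frac{\|V\|(B_r(a))}{\omega_nr^n}
\end{equation*}
exists at every $a\in\Gamma$.

We also use the maximum principle for stationary varifolds
\cite{SW89,Whi10}. Suppose that the support of a stationary $n$-varifold
lies on one side of a connected smooth hypersurface and touches it. Suppose
also that the mean curvature of the hypersurface, with respect to the normal
pointing to that side, is nonnegative. Then the hypersurface is minimal and
is contained in the support.

\subsection{The wedge condition}

We say that coordinates $(x,y,z)$ centered at $p\in\Gamma$ are adapted if
$\Gamma=\{y=z=0\}$ and the metric is Euclidean at $p$. A varifold satisfies
the \emph{wedge condition} at $p$ if, in some adapted chart, its support
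lies in $W_\Lambda$ for some $\Lambda<\infty$. The following version of
Hopf's lemma is the only place where the first three theorems use the
domain $\Omega$.

\begin{lemma}\label{wedge}
Let $V$ be as in Theorem~\ref{main}, and let $p\in\Gamma$. In a small
neighborhood of $p$, denote the two components of
$\partial\Omega\setminus\Gamma$ by $S_\pm$. Then
\begin{equation}\label{split}
 V=\theta_+|S_+|+\theta_-|S_-|+V',
\end{equation}
where $\theta_\pm$ are nonnegative integers, $S_\pm$ is minimal if
$\theta_\pm>0$, and $V'$ satisfies {\rm(S1)--(S3)} and the wedge condition
at $p$. If $\Omega$ is strictly mean-convex, then $V'=V$, and the chart and
$\Lambda$ can be chosen independently of $V$.
\end{lemma}

\begin{proof}
If $\spt V$ meets $S_+$, the maximum principle shows that $S_+$ is minimal
and contained in $\spt V$. Then $S_+\setminus\sing V$ is a component of
$\reg V$, and we remove it. We treat $S_-$ in the same way. The remaining
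varifold $V'$ satisfies (S1)--(S3). Its support contains neither $S_+$ nor
$S_-$, and is therefore disjoint from both.

Let $y$ be the signed distance from $S=\partial\Omega$, positive in
$\Omega$. Let $z$ be the signed distance from $\Gamma$ inside $S$, and let
$x$ be normal coordinates on $\Gamma$. We extend them along normal geodesics
and obtain an adapted chart. For a small function $h$ on $S$, the mean
curvature of the graph $\{y=h\}$, with respect to the normal in the
direction of increasing $y$, is
\begin{equation}\label{graphH}
 H(h)=H_S+L_Sh+O(\|h\|_{C^2}^2).
\end{equation}
Here $H_S\ge0$, and the Jacobi operator $L_S$ is the sum of $\Delta_S$ and a
bounded potential.

We fix a small $R>0$. For each $a\in\Gamma$ in a compact neighborhood of
$p$, and on each side of $\Gamma$, there is a closed geodesic ball
$D\subset S$ of radius $R$ which meets $\Gamma$ only at $a$. Let $\varrho$ be
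the distance from its center, and put
$\psi=e^{-\lambda\varrho^2}-e^{-\lambda R^2}$. For large $\lambda$, the
function $L_S\psi$ has a positive lower bound on $\{R/2\le\varrho\le R\}$.
By \eqref{graphH}, there are $t_0,\eta_0>0$, independent of $D$, such that
\begin{equation}\label{barrier}
 H\bigl(t(\psi-\eta)\bigr)>0\quad\text{on }\{R/2\le\varrho\le R\},
 \qquad0<t\le t_0,\quad0\le\eta\le\eta_0 .
\end{equation}
The inner balls $\{\varrho\le R/2\}$ all lie in one compact subset of
$S\setminus\Gamma$. On the part of $\spt V'$ above this set we have
$y\ge y_0>0$. We decrease $t_0$ so that $t_0\max\psi<y_0$.

We claim that $y\ge t_0\psi$ on the part of $\spt V'$ above $D$. Otherwise,
for some small $\eta>0$, the infimum $t$ of $y/(\psi-\eta)$ on
$\spt V'\cap\{\psi>\eta\}$ is less than $t_0$. The set $\{\psi\ge\eta\}$ is
a compact subset of $S\setminus\Gamma$, so $y$ has a positive lower bound on
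the part of $\spt V'$ above it. Thus $t$ is positive and is attained. At a
minimum point we have $y<y_0$, and hence $\varrho>R/2$. Near this point,
$\spt V'$ lies above the graph of $t(\psi-\eta)$ and touches it. This
contradicts \eqref{barrier} and the maximum principle.

Along the geodesic of $S$ from $a$ to the center of $D$, we have
$\varrho=R-|z|$ and $\psi\ge c|z|$. The claim therefore gives
$y\ge ct_0|z|$ on $\spt V'$ near $p$.

If $H_S>0$, then $\theta_\pm=0$. Moreover, for small $t_0$ the inequality in
\eqref{barrier} holds on all of $D$. The constant $y_0$ is then not needed,
and $t_0$ is independent of $V$.
\end{proof}

\subsection{Cones and the number of sheets}

We fix $\Lambda$. For $q\ge0$, let $\W_q^n$ be the class of integral
$n$-varifolds in $\R^{n+1}$ which satisfy (S1)--(S3) with
$\Gamma=\Gamma_0$, are supported in $W_\Lambda$, and obey
\begin{equation}\label{growth}
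 \|V\|(B_R(a))\le\frac q2\,\omega_nR^n
 \qquad\text{for }a\in\Gamma_0,\ R>0 .
\end{equation}
By monotonicity, \eqref{growth} is equivalent to $\Theta_\infty(V)\le q/2$,
where $\Theta_\infty(V)$ is the limit of the area ratios as $R\to\infty$.
This limit does not depend on the center.

In an adapted chart, for $a\in\Gamma$ and $r>0$, we denote by $V_{a,r}$ the
image of $V$ under $X\mapsto(X-a)/r$. We regard it as a varifold for the
metric with coefficients $\mathbf g_{ij}(a+rX)$. These metrics converge
smoothly to the Euclidean metric as $(a,r)\to(p,0)$.

\begin{lemma}\label{limits}
In the compactness statement of Lemma~\ref{interior} with a fixed metric,
the convergence holds in all of $N$, and the limit has no mass on $\Gamma$.
In particular, $\W_q^n$ is compact.

Suppose that $V_j\to V$ is such a sequence, and that all the supports lie in
$W_\Lambda$ in a fixed adapted chart at $p$. If $a_j\in\Gamma$, $a_j\to p$,
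and $r_j\to0$, then a subsequence of $(V_j)_{a_j,r_j}$ converges to an
element of $\W_q^n$ with $q=2\Theta(V,p)$.
\end{lemma}

\begin{proof}
The $\delta$-neighborhood of a compact part of $\Gamma$ is covered by
$C\delta^{1-n}$ balls of radius $2\delta$ centered on $\Gamma$. By
Lemma~\ref{allard}(i), its mass is at most $C\delta$, uniformly in $j$.
This proves the first assertion.

For the second, we fix $b\in\Gamma_0$, $R>0$, and a small $s>0$. The centers
$a_j+r_jb$ tend to $p$, so monotonicity gives
\begin{equation*}
 \limsup_{j\to\infty}\frac{\|V_j\|(B_{Rr_j}(a_j+r_jb))}{(Rr_j)^n}
 \le e^{Cs}\,\frac{\|V\|(\overline{B_s(p)})}{s^n}.
\end{equation*}
The right side tends to $\omega_n\Theta(V,p)$ as $s\downarrow0$. We now
apply Lemma~\ref{interior} to the rescaled varifolds, and repeat the
covering argument to exclude mass on $\Gamma_0$.
\end{proof}

The next lemma is a case of Allard's description of cones in a wedge
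\cite[Section~5]{All75}. We include a short proof for our class.

\begin{lemma}\label{cones}
If $V\in\W_q^n$ and $X\cdot\nu=0$ on $\reg V$, then $V$ is an open book with
boundary $\Gamma_0$.
\end{lemma}

\begin{proof}
On $\reg V$ we have $y>0$, and we set $\tau=z/y$. Since $y$ and $z$ are
harmonic on $\reg V$,
\begin{equation*}
 \Div(y^2\nabla\tau)=0,\qquad|\tau|\le\Lambda,\qquad
 y|\nabla\tau|\le1+\Lambda .
\end{equation*}
The position vector is tangent and $\tau$ is homogeneous of degree zero, so
$\nabla\tau\cdot\nabla|X|=0$. Let $\zeta\ge0$ be a compactly supported radial
cutoff. Let $0\le\phi\le1$ be smooth, equal to zero on $(-\infty,1]$ and to
one on $[2,\infty)$. We test the equation with $\tau\zeta\phi(y/\delta)$,
which is permitted by \eqref{capacity}. The term containing $\nabla\zeta$
vanishes, and we obtain
\begin{equation*}
 \int y^2|\nabla\tau|^2\zeta\,\phi(y/\delta)\,d\|V\|
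 \le C\|V\|\bigl(\spt\zeta\cap\{y\le2\delta\}\bigr).
\end{equation*}
The right side tends to zero with $\delta$. Thus $\tau$ is constant on each
component $M$ of $\reg V$, and $M$ lies in an open half-hyperplane $P$
bounded by $\Gamma_0$. It is open and closed in the connected set
$P\setminus\sing V$, and hence equals this set. By \eqref{growth}, there are
finitely many components.
\end{proof}

To count the sheets, we put $\rho=(y^2+z^2)^{1/2}$ and consider the box
\begin{equation*}
 K=\{|x|<1,\ 1<\rho<2\}.
\end{equation*}
We fix $\Phi(X)=\phi_1(x)\phi_2(\rho)$, where
$\phi_1\in C_c^\infty(\{|x|<1\})$ and $\phi_2\in C_c^\infty((1,2))$ are
nonnegative and have integral one. We define
\begin{equation*}
 m(V)=\int\Phi\,d\|V\|,\qquad m_V(a,r)=m(V_{a,r}).
\end{equation*}
The function $m_V$ is continuous in $(a,r)$. Every half-hyperplane bounded
by $\Gamma_0$ contributes exactly one to $m$. Hence, for an open book, $m_V$
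is constant and equals the total multiplicity, which is twice the density.

Suppose that $V$ satisfies (S1)--(S3) and the wedge condition at $p$. Every
limit of $V_{p,r}$ as $r\downarrow0$ has constant area ratio at the origin.
It is an open book by Lemmas~\ref{allard}, \ref{limits}, and~\ref{cones}.
It follows that
\begin{equation}\label{smallscale}
 \lim_{r\downarrow0}m_V(p,r)=2\Theta(V,p)\in\{0,1,2,\dots\}.
\end{equation}
For $V\in\W_q^n$, the same reasoning applies to the limits of $V_{0,R}$ as
$R\to\infty$. Thus $2\Theta_\infty(V)$ is an integer and, for each fixed
$\delta>0$,
\begin{equation}\label{largescale}
 \lim_{R\to\infty}\ \sup_{a\in\Gamma_0\cap B_R}
 \bigl|m_V(a,\delta R)-2\Theta_\infty(V)\bigr|=0 .
\end{equation}

\section{Stability in the directions of the boundary}\label{direction}

In this section, we prove an upper bound and a lower bound for the same
curvature integral. The upper bound holds on large balls and comes from
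stability. The lower bound holds on any box in which the counting function
is halfway between two integers.

Let $V\in\W_q^n$. We denote by $\nu'=(\nu_1,\dots,\nu_{n-1})$ the projection
of the normal onto $\Gamma_0$, and put $w=|\nu'|$. On $\reg V$ we define
\begin{equation*}
 \G=
 \begin{cases}
 |A|^2w,&n=2,\\
 |\nabla\nu'|^2-|\nabla w|^2,&n\ge3,
 \end{cases}
\end{equation*}
with the value zero where $w=0$. These expressions do not depend on the
local choice of the sign of $\nu$. For $n\ge3$ and $w>0$, we have
\begin{equation}\label{kato}
 \G=w^2\,|\nabla(\nu'/w)|^2 .
\end{equation}
In both cases $\G\ge0$, and $\int\G\,d\|V\|$ scales like length to the power
$n-2$.

\subsection{The integral estimate}

The following estimate requires regularity at the boundary, because it uses
the boundary values of $w$. This regularity is needed only qualitatively.

\begin{proposition}\label{upper}
Let $V\in\W_q^n$, and suppose that every point of $\Gamma_0$ is a regular
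boundary point. Then
\begin{equation}\label{uppereq}
 \int_{B_R}\G\,d\|V\|\le C(n)\,qR^{n-2}\qquad\text{for every }R>0 .
\end{equation}
\end{proposition}

\begin{proof}
We attach to each local sheet in \eqref{regular} its own copy of the
boundary. This turns $\reg V$ into the interior of a smooth manifold with
boundary $M$, on which the multiplicity is locally constant. All integrals
over $M$ and $\partial M$ include this multiplicity. The sheets contain
$\Gamma_0$, so $\nu'=0$ on $\partial M$. We write
\begin{equation*}
 Q(\varphi)=\int_M\bigl(|\nabla\varphi|^2-|A|^2\varphi^2\bigr).
\end{equation*}
By (S2), applied on each component, $Q(\varphi)\ge0$ for every compactly
supported Lipschitz function on $M$ which vanishes on $\partial M$.

Let $\eta$ be a compactly supported Lipschitz function on $\R^{n+1}$ which
vanishes near $\sing V$. The Jacobi equation $\Delta\nu'+|A|^2\nu'=0$ gives
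\begin{equation*}
 \Div\left(\tfrac12\eta^2\nabla(w^2)\right)
 =\eta^2\bigl(|\nabla\nu'|^2-|A|^2w^2\bigr)+2\eta w\nabla w\cdot\nabla\eta .
\end{equation*}
The left side has integral zero, since $\nabla(w^2)=0$ on $\partial M$.
Expanding $Q(w\eta)$, we find
\begin{equation}\label{directional}
 0\le Q(w\eta)=\int_Mw^2|\nabla\eta|^2
 -\int_M\bigl(|\nabla\nu'|^2-|\nabla w|^2\bigr)\eta^2 .
\end{equation}
Both $\nabla\nu'$ and $\nabla w$ vanish almost everywhere on $\{w=0\}$.

Suppose first that $n\ge3$. By the boundary regularity,
$\sing V\cap\overline{B_{2R}}$ is a compact set disjoint from $\Gamma_0$. We
take $\eta=\chi_k\zeta$ in \eqref{directional}, where $\chi_k$ is as in
\eqref{capacity} and equals one near $\Gamma_0$, and where $\zeta$ equals one
on $B_R$, vanishes outside $B_{2R}$, and has $|D\zeta|\le2/R$. Fatou's lemma
and \eqref{growth} give \eqref{uppereq}.

Now let $n=2$. Then $\sing V$ is empty, $w=|\nu_1|$, and the last integral
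in \eqref{directional} is zero. We first show that $w$ is a Jacobi field, by
the logarithmic cutoff argument familiar from \cite{BCN97}. Let $\eta_R$
equal one on $B_R$, vanish outside $B_{R^2}$, and be linear in $\log|X|$ in
between. Quadratic area growth gives $Q(w\eta_R)\le C/\log R$. For
$\varphi\in C_c^\infty(\reg V)$ and large $R$, the Cauchy--Schwarz
inequality for the nonnegative form $Q$ yields
\begin{equation*}
 \left|\int_M\bigl(\nabla w\cdot\nabla\varphi-|A|^2w\varphi\bigr)\right|^2
 \le Q(w\eta_R)\,Q(\varphi)\longrightarrow0 .
\end{equation*}
Hence $\Delta w+|A|^2w=0$. By the strong maximum principle, on each
component of $M$ either $w\equiv0$ or $w>0$ in the interior. Components of
the first kind do not contribute to \eqref{uppereq}, and we discard them.
On the others we choose the normal so that $w=\nu_1$. Then $w$ is smooth up
to the boundary, and Hopf's lemma gives $\partial_\mu w>0$ on $\partial M$,
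where $\mu$ is the inner conormal.

The boundary $\partial M$ is a finite covering of the line $\Gamma_0$. It
thus consists of copies of that line, whose total multiplicity is at most
$q$ by \eqref{growth}. Along one of them we write
$\mu=(0,\cos\alpha(x),\sin\alpha(x))$, with $|\alpha|<\pi/2$. There
$\nu=\pm(0,-\sin\alpha,\cos\alpha)$, and the symmetry of $A$ gives
\begin{equation*}
 \partial_\mu w=\partial_\mu\nu\cdot e_1
 =\partial_{e_1}\nu\cdot\mu=\mp\alpha'(x).
\end{equation*}
Thus $\alpha'$ never vanishes. The function $\alpha$ is monotone, and the
integral of $\partial_\mu w$ over this line is at most $\pi$.

Finally, we choose a smooth cutoff $0\le\zeta\le1$ equal to one on $B_R$,
supported in $B_{2R}$, with $|D^2\zeta|\le CR^{-2}$. Minimality implies
$|\Delta\zeta|\le CR^{-2}$ on $M$. By Green's formula,
\begin{equation*}
 \int_M|A|^2w\zeta=-\int_Mw\Delta\zeta+\int_{\partial M}\zeta\,\partial_\mu w
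 \le Cq+\pi q .
\end{equation*}
This is \eqref{uppereq} for $n=2$.
\end{proof}

\subsection{The cost of a change in the number of sheets}

We turn to the lower bound, for which no boundary regularity is assumed.
When $n\ge3$, the vanishing of $\G$ only produces a cylinder over a surface.
We therefore need the classification in dimension two as a hypothesis.

\begin{lemma}\label{cost}
Let $n\ge2$ and $q\ge0$. If $n\ge3$, assume that every element of $\W_q^2$
is an open book. Then there is $\kappa=\kappa(n,q,\Lambda)>0$ such that, for
$V\in\W_q^n$, $a\in\Gamma_0$, and $r>0$,
\begin{equation*}
 m_V(a,r)\in\tfrac12+\mathbb Z
 \quad\Longrightarrow\quad
 \int_{a+rK}\G\,d\|V\|\ge\kappa r^{n-2}.
\end{equation*}
\end{lemma}

\begin{proof}
By scaling, we may take $a=0$ and $r=1$. If the assertion fails, there are
$V_j\in\W_q^n$ with $m(V_j)\in\frac12+\mathbb Z$ and
$\int_K\G\,d\|V_j\|\to0$. A subsequence converges to some $V\in\W_q^n$, and
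$m(V)\in\frac12+\mathbb Z$. The convergence is smooth near each point of
$\reg V$. Hence $\G=0$ on $K\cap\reg V\cap\{w>0\}$, and so on all of
$K\cap\reg V$.

Let $M$ be a component of $\reg V$ which meets $K$. We will show that $|M|$
is the varifold of a half-hyperplane bounded by $\Gamma_0$. Each such
component then contributes its multiplicity to $m(V)$. Thus $m(V)$ is an
integer, which is a contradiction.

Suppose that $n=2$. The function $|A|^2w^2$ is real analytic on $M$ and
vanishes on an open set. Hence $A\equiv0$ or $w\equiv0$ on $M$. In the
second case $e_1$ is tangent, so $A(e_1,\cdot)=0$, and again $A\equiv0$
because its trace is zero. Since $\sing V$ is empty, $M$ is a component of
$P\setminus\Gamma_0$ for some plane $P$. If $P$ did not contain $\Gamma_0$,
then $P\setminus\Gamma_0$ would be connected, and $P$ would lie in
$W_\Lambda$. This is impossible, so $M$ is a half-plane bounded by
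$\Gamma_0$.

Suppose that $n\ge3$. Either $w=0$ on $M\cap K$, or \eqref{kato} shows that
$\nu'$ has a fixed direction on some open subset of $M$. In both cases there
is a subspace $L\subset\Gamma_0$ of dimension $n-2$ which is tangent to $M$
on an open set. By analyticity, $L$ is tangent to $M$ everywhere. The
varifold $|M|$ satisfies (S1)--(S3). For $e\in L$ and
$\varphi\in C_c^1(\R^{n+1}\setminus\Gamma_0)$, stationarity gives
\begin{equation*}
 0=\int_M\Div_M(\varphi e)\,d\mathcal H^n
  =\int_M\partial_e\varphi\,d\mathcal H^n .
\end{equation*}
The weight of $|M|$ is thus invariant under translations in $L$, and
$\overline M\setminus\Gamma_0=\Sigma\times L$ for a set
$\Sigma\subset L^\perp\cong\R^3$. A singular point of $\Sigma$ would produce
an $(n-2)$-dimensional subset of $\sing V$, contrary to
Lemma~\ref{interior}. Hence $\Sigma$ is a smooth minimal surface, properly
embedded in the complement of the line $\Gamma_0\cap L^\perp$ and contained
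in the wedge.

We test (S2) on $\Sigma\times L$ with the product of a function on $\Sigma$
and a cutoff on a large ball of $L$. Letting the radius tend to infinity, we
obtain (S2) for $\Sigma$. By Fubini's theorem, $\Sigma$ has locally finite
area in $\R^3$, and the limit at infinity of its monotone area ratio equals
$\Theta_\infty(|M|)\le q/2$. Therefore $|\Sigma|\in\W_q^2$, and it is an open
book by hypothesis. Since $M$ is connected, $\Sigma$ is a single half-plane.
\end{proof}

\section{Rigidity and boundary sheeting}\label{induction}

We now prove the global and the local statements together. For an integer
$q\ge0$, we consider the following two assertions. Both refer to all
dimensions $n\ge2$ and all $\Lambda<\infty$, and the second refers to all
ambient manifolds.
\begin{itemize}[leftmargin=14mm]
\item[$(\mathrm B_q)$] Every element of $\W_q^n$ is an open book with
boundary $\Gamma_0$.
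\item[$(\mathrm R_q)$] If $V$ satisfies (S1)--(S3) and the wedge condition
at $p\in\Gamma$, and if $\Theta(V,p)\le q/2$, then $p$ is a regular boundary
point.
\end{itemize}
The assertion $(\mathrm B_0)$ is trivial. We will show that
$(\mathrm R_{q-1})$ implies $(\mathrm B_q)$, and that $(\mathrm B_q)$ implies
$(\mathrm R_q)$.

\subsection{Rigidity from regularity at lower density}

The first implication compares the two estimates of
Section~\ref{direction}.

\begin{proposition}\label{rigid}
For $q\ge1$, the assertion $(\mathrm R_{q-1})$ implies $(\mathrm B_q)$.
\end{proposition}

\begin{proof}
We apply the following argument first for $n=2$ and then for $n\ge3$. In
this order, Lemma~\ref{cost} is available in both cases.

Let $V\in\W_q^n$, and put $\ell=2\Theta_\infty(V)$. This is an integer not
greater than $q$. If $2\Theta(V,a)=\ell$ for some $a\in\Gamma_0$, then the
area ratio at $a$ is constant, and $V$ is an open book by
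Lemmas~\ref{allard} and~\ref{cones}. Suppose that there is no such point.
By monotonicity and \eqref{smallscale},
\begin{equation}\label{drop}
 \lim_{r\downarrow0}m_V(a,r)=2\Theta(V,a)\le\ell-1\le q-1
 \qquad\text{for every }a\in\Gamma_0 .
\end{equation}
Every point of $\Gamma_0$ is then regular by $(\mathrm R_{q-1})$, and
Proposition~\ref{upper} applies.

We fix $\delta\in(0,1)$. By \eqref{largescale}, there is $R$ such that
$m_V(a,\delta R)>\ell-\frac12$ for all $a\in\Gamma_0\cap B_R$. In view of
\eqref{drop} and the continuity of $m_V$, each such $a$ has a radius
$r(a)\in(0,\delta R)$ with
\begin{equation*}
 m_V(a,r(a))=\ell-\tfrac12 .
\end{equation*}
Vitali's covering lemma provides countably many disjoint balls
$\Gamma_0\cap B_{r_i}(a_i)$, with $r_i=r(a_i)$, whose fivefold dilates cover
$\Gamma_0\cap B_R$. The boxes $a_i+r_iK$ project onto these balls. They are
therefore disjoint, and they lie in $B_{4R}$. Lemma~\ref{cost} and
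Proposition~\ref{upper} now give
\begin{equation*}
 R^{n-1}\le\sum_i(5r_i)^{n-1}
 \le5^{n-1}\delta R\sum_ir_i^{n-2}
 \le\frac{5^{n-1}\delta R}{\kappa}\int_{B_{4R}}\G\,d\|V\|
 \le\frac{C(n)\,q}{\kappa}\,\delta R^{n-1}.
\end{equation*}
The constant $\kappa$ is independent of $\delta$. A sufficiently small
$\delta$ gives a contradiction.
\end{proof}

\subsection{Separation of the sheets}

For the second implication, we use rigidity at all nearby centers and all
small scales. This separates the sheets away from $\Gamma$, and Allard's
theorem then applies to each of them. We state the result for sequences, so
that it also yields the uniform estimates.

\begin{proposition}\label{sheets}
Assume $(\mathrm B_q)$. Let $V_j$ satisfy {\rm(S1)--(S3)}, with supports in
$W_\Lambda$ in a fixed adapted chart at $p$. Suppose that $V_j\to V$ and
$\ell=2\Theta(V,p)\le q$. Then there is a neighborhood $O$ of $p$ in which,
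for all large $j$, the varifold $V_j$ has the form \eqref{regular} with
$\sum_i\theta_i=\ell$. The sheets satisfy $C^k$ bounds up to the boundary,
for every $k$, which are independent of $j$. In particular,
$(\mathrm B_q)$ implies $(\mathrm R_q)$.
\end{proposition}

\begin{proof}
We use cylindrical coordinates $y=\rho\cos\alpha$ and $z=\rho\sin\alpha$,
with $|\alpha|<\pi/2$ on the wedge. By Lemma~\ref{limits} and
$(\mathrm B_q)$, every subsequential limit of $(V_j)_{a,r}$ as
$(j,a,r)\to(\infty,p,0)$ is an open book. An open book is smooth away from
$\Gamma_0$, and its normal is parallel to $\partial_\alpha$. By
Lemma~\ref{interior}, the convergence is smooth near $\overline K$.

We fix a small $\eta\in(0,1/4)$. Arguing by contradiction, we obtain $s>0$
and $j_0$ with the following properties. Whenever $j\ge j_0$, $a\in\Gamma$,
$|a|<s$, and $0<r<s$,
\begin{enumerate}[label=(\alph*)]
\item $m_{V_j}(a,r)$ is within $\eta$ of an integer;
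\item the support of $(V_j)_{a,r}$ is smooth in $K$, and its normal line
makes an angle less than $\eta$ with $\partial_\alpha$.
\end{enumerate}
For fixed $j$, the integer in (a) is independent of $(a,r)$, since
$m_{V_j}$ is continuous on a connected set. By \eqref{smallscale}, there is
$r_1<s$ with $|m_V(p,r_1)-\ell|<1/4$. As $m_{V_j}(p,r_1)\to m_V(p,r_1)$, the
integer in (a) equals $\ell$ for large $j$.

Every point with $|x|<s$ and $0<\rho<s$ lies in the box $a+rK$ with
$a=(x,0,0)$ and $r=2\rho/3$. By (b), the projection
\begin{equation*}
 \spt V_j\cap\{|x|<s,\ 0<\rho<s\}\longrightarrow\{|x|<s\}\times(0,s),
 \qquad X\longmapsto(x,\rho),
\end{equation*}
is a local diffeomorphism. It is proper, because the support is closed and
the circles of constant $(x,\rho)$ are compact. It is thus a finite covering,
possibly empty, of a simply connected set. Consequently, this part of the
support consists of disjoint smooth graphs
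\begin{equation*}
 M_{i,j}=\{\alpha=\alpha_{i,j}(x,\rho)\},
\end{equation*}
each with a constant multiplicity $\theta_{i,j}$. If $\eta$ and $s$ are small
enough in terms of $q$, then (b) shows that each graph contributes almost
exactly its multiplicity to $m_{V_j}(p,s/4)$. Hence
$\sum_i\theta_{i,j}=\ell$.

Each $|M_{i,j}|$ satisfies (S1) in the cylinder $\{|x|<s,\ \rho<s\}$, and its
support contains the part of $\Gamma$ in this cylinder. Consider a limit of
$|M_{i,j}|_{p,r}$ as $(j,r)\to(\infty,0)$. Its weight is bounded by that of
an open book, so it has no mass on $\Gamma_0$. Away from $\Gamma_0$ it is a
smooth limit of single graphs over the variables $(x,\rho)$. It is therefore
one half-hyperplane with multiplicity one. It follows that there is a fixed
small $r_2>0$ such that
\begin{equation*}
 \mathcal H^n\bigl(M_{i,j}\cap B_{r_2}(p)\bigr)
 \le\left(\tfrac12+\delta_0\right)\omega_nr_2^n
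\end{equation*}
for every $i$ and all large $j$. By Lemma~\ref{allard}(ii) and Schauder
estimates, the closure of $M_{i,j}$ is a smooth hypersurface with boundary
$\Gamma$ in a fixed neighborhood of $p$, with uniform bounds.

Suppose that two different sheets had the same inner conormal at a point of
$\Gamma$. Near that point, both would be graphs over the same half-hyperplane.
Their difference would solve a linear elliptic equation, have a strict sign
in the interior, and vanish together with its gradient at a boundary point.
This contradicts Hopf's lemma. We have proved \eqref{regular}. The last
assertion follows by taking $V_j=V$.
\end{proof}

\subsection{Proofs of the regularity and compactness theorems}

By Propositions~\ref{rigid} and~\ref{sheets}, the assertions
$(\mathrm B_q)$ and $(\mathrm R_q)$ hold for every $q\ge0$.

\begin{proof}[Proof of Theorem~\ref{bernstein}]
The growth assumption gives $\Theta_\infty(V)<\infty$. Thus $V\in\W_q^n$ for
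some integer $q$, and we apply $(\mathrm B_q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $p\in\Gamma$, and decompose $V$ as in \eqref{split}. The density
$\Theta(V',p)$ is finite, so $p$ is a regular boundary point of $V'$. The
sheets of $V'$ lie in the wedge $\{|z|\le\Lambda y\}$, whereas
$S_\pm=\{y=0,\ \pm z>0\}$. They are therefore disjoint from $S_\pm$, and their
conormals differ from those of $S_\pm$. Hence $p$ is a regular boundary point
of $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compact}]
Compactness follows from Lemma~\ref{limits}. Let $V_j\to V$ in
$\mathcal S_E$ and $p\in\Gamma$. By Lemma~\ref{wedge}, all the supports lie
in one wedge in one adapted chart at $p$. Proposition~\ref{sheets} gives
exactly $2\Theta(V,p)$ sheets, counted with multiplicity, with uniform $C^k$
bounds. We order them by their angle $\alpha$. Every subsequence has a
further subsequence along which they converge smoothly, and the limits must
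be the ordered sheets of $V$. The whole sequence therefore converges.

If the last assertion failed, there would be $V_j\in\mathcal S_E$ and points
$X_j\to p\in\Gamma$ which are singular for $V_j$ or at which the curvature
tends to infinity. After passing to a convergent subsequence, this
contradicts the smooth convergence near $p$.
\end{proof}

\begin{remark}
Theorem~\ref{main} remains true if (S2) is replaced by the assumption that
the quadratic form in (S2) has finite index. Indeed, the support of a test
function has positive distance from $p\in\Gamma$. If (S2) failed in every
ball about $p$, we could therefore choose infinitely many negative test
functions with disjoint supports.
\end{remark}

\section{Limit interfaces with Dirichlet data}\label{dirichlet}

In this section, we deduce Theorem~\ref{phase} from Theorem~\ref{main}. A
limit interface is known to be stationary only inside $\Omega$, so we must
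first keep it away from $\partial\Omega\setminus\Gamma$. We do this by
sliding a one-dimensional transition into the domain from outside.

\begin{lemma}\label{clear}
Under the assumptions of Theorem~\ref{phase}, every point
$Y_0\in\partial\Omega\setminus\Gamma$ has a neighborhood in
$\overline\Omega$ on which $|u_j|\to1$ uniformly.
\end{lemma}

\begin{proof}
We choose a small $R>0$ such that $\partial\Omega\cap\overline{B_R(Y_0)}$ is
connected and disjoint from $\Gamma$. After changing the sign of $u_j$ if
necessary, we have $u_j=1$ on this set for large $j$.

For $0<\delta\ll R$, we consider the graph of $\delta(1-4|Y-Y_0|^2/R^2)$ over
$\partial\Omega\cap B_{2R}(Y_0)$, in the direction of the inner normal. Let
$h$ be the signed distance from this graph, positive on the outer side, and
set
\begin{equation*}
 D=\overline\Omega\cap\overline{B_R(Y_0)}\cap\{h\ge-\delta\}.
\end{equation*}
We fix $\delta$ so small that $D$ is disjoint from $\partial B_R(Y_0)$, that
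$h$ is smooth near $D$, and that
\begin{equation*}
 h(Y_0)>0,\qquad h\le2\delta\quad\text{and}\quad\Delta h\ge c_0>0
 \quad\text{in }D .
\end{equation*}
The last inequality follows from strict mean convexity.

Let $g(s)=\tanh(s/\sqrt2)$, so that $g''=F'(g)$. With
$\varepsilon=\varepsilon_j$ and $0\le t\le3\delta$, we put
\begin{equation*}
 b_t=g\left(\frac{h-t}{\varepsilon}\right)-\varepsilon^2 .
\end{equation*}
Since $|Dh|=1$, we have
\begin{equation*}
 \varepsilon^2\Delta b_t-F'(b_t)
 =\varepsilon g'\Delta h+F'(g)-F'(g-\varepsilon^2).
\end{equation*}
Where $|g|\ge3/4$, the last difference is positive for small $\varepsilon$,
because $F''>0$ there. Where $|g|\le3/4$, the first term is at least
$c\varepsilon$ and the difference is $O(\varepsilon^2)$. Thus $b_t$ is a strict
subsolution in $D$ for large $j$.

We have $b_t<1$ everywhere. For large $j$, we also have $b_t<-1$ wherever
$h-t\le-\delta$. Hence $b_t<u_j$ on $\partial D$ for all $t\in[0,3\delta]$, and
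$b_{3\delta}<u_j$ in $D$. A strict subsolution cannot touch $u_j$ from below
at an interior point. Decreasing $t$ to zero, we obtain $u_j>b_0$ in $D$.
Since $h(Y_0)>0$, the functions $b_0$ tend uniformly to one near $Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{phase}]
By \cite[Theorem~1]{HT00}, every point of $\spt V\cap\Omega$ is a limit of
points at which $|u_j|\le1/2$. Lemma~\ref{clear} therefore gives
$\spt V\cap\partial\Omega\subset\Gamma$. The energy bound shows that $V$ has
finite mass. It is thus an integral varifold in $\R^{n+1}$, supported in
$\overline\Omega$ and stationary in $\R^{n+1}\setminus\Gamma$.

We fix $p\in\Gamma$. There is $r>0$ such that, for each $s\in(0,r)$,
infinitely many $u_j$ are stable in
$\Omega\cap(B_r(p)\setminus\overline{B_s(p)})$. Otherwise we could choose
arbitrarily many disjoint annuli about $p$, in each of which $u_j$ is
unstable for all large $j$. This would contradict the index bound.

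In each of these annular regions, $V$ is a limit of stable solutions. By
Tonegawa \cite{Ton05} and Tonegawa--Wickramasekera \cite[Theorem~2.1]{TW12},
it satisfies (S2) there, and its singular set there is empty or has dimension
at most $n-7$. Every compact subset of $\spt V\cap B_r(p)\setminus\Gamma$ lies
in one such region. Hence $V$ satisfies (S1)--(S3) with $N=B_r(p)$, and
Theorem~\ref{main} shows that $p$ is a regular boundary point.
\end{proof}

\end{document}
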